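\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\PP}{{\bf P}}
\newcommand{\EE}{{\bf E}}
\newcommand{\MM}{{\bf M}}
\newcommand{\ZZ}{{\bf Z}}
\newcommand{\RR}{{\bf R}}
\newcommand{\eps}{\epsilon}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}}
\title{Blackwell's renewal theorem and the speed of the interface in first passage percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study first passage percolation on $\ZZ^d$, $d\geq 2$, with continuous passage times of finite mean. Concentration estimates locate the passage time $a_{0,n}$ only within a window that grows with $n$, so they do not describe the growth during a time interval of fixed length. We prove the analogue of Blackwell's renewal theorem: $\sum_n \PP[t<a_{0,n}\leq t+h]\to h/\mu$ for every $h>0$, where $\mu$ is the time constant. We also show that the expected number of vertices reached during $(t,t+h]$ is asymptotic to $hd\,{\rm vol}({\bf B})t^{d-1}$, where ${\bf B}$ is the asymptotic shape. As a consequence, the expected size of the interface has order $t^{d-1}$ at every large time. For exponential passage times we identify its asymptotic constant.
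\end{abstract}

\section{Introduction of the model and results.}

Give the nearest neighbor edges $e$ of $\ZZ^d$, $d\geq 2$, independent passage times $t(e)\geq 0$ with distribution $F$. The time $T(\gamma)$ of a path is the sum of the times of its edges, and $T(x,y)$ is the infimum of $T(\gamma)$ over paths from $x$ to $y$. We write
$$T_x=T({\bf 0},x),\qquad a_{0,n}=T_{(n,0,\dots,0)},\qquad B(t)=\{x\in\ZZ^d: T_x\leq t\}.$$
Our only assumption is that
\begin{equation}\label{hyp}
F\mbox{ is continuous and }\EE t(e)<\infty .
\end{equation}
Almost surely any two vertices are then joined by a unique optimal path, their {\em geodesic}. There is a norm $\mu$ on $\RR^d$, the {\em time constant}, with $T_{nx}/n\to\mu(x)$. Its unit ball ${\bf B}$ is the asymptotic shape of $B(t)/t$ (Cox and Durrett (1981), Kesten (1986)).

Much work has gone into the distance between $T_x$ and $\mu(x)$. Kesten (1993), Talagrand (1995) and Alexander (1997) bounded it by $|x|^{1/2}$, up to logarithms, under an exponential moment. Zhang (2010) replaced the exponential moment by a moment of order $1+\eta$, and Damron and Kubota (2016) obtained sharper bounds with low moments. The variance is $O(|x|/\log|x|)$ (Benjamini, Kalai and Schramm (2003), Damron, Hanson and Sosoe (2015)). For rotationally invariant models a power saving is known (Basu, Sidoravicius and Sly (2026), Armstrong and Bou-Rabee (2026)).

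Zhang (2010) motivates such estimates by the problem of the speed and the roughness of the interface of $B(t)$. However, they give the speed only as an average over time intervals longer than the fluctuations. Even the conjectured planar order $t^{1/3}$ would leave open whether the growth comes in bursts. For sums of i.i.d.\ variables, Blackwell's theorem (1948) excludes bursts. Hammersley and Welsh (1965) introduced first passage percolation as a generalized renewal theory, and analogues of the elementary renewal theorem, which concerns long intervals, are developed there and in Smythe and Wierman (1978). To our knowledge no analogue of Blackwell's theorem has been proved on $\ZZ^d$. We prove one.

\head{Theorem 1.} {\em Assume (\ref{hyp}). For every $w\in\ZZ^d\setminus\{{\bf 0}\}$ and every $h>0$,
$$\lim_{t\to\infty}\sum_{n\geq 0}\PP[t<T_{nw}\leq t+h]=\frac{h}{\mu(w)}.$$}

The same holds for the whole interface, and in every part of it.

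\head{Theorem 2.} {\em Assume (\ref{hyp}). Let $h>0$, and let $f$ be a continuous function on $\RR^d\setminus\{{\bf 0}\}$ that is constant along rays. Then
$$\lim_{t\to\infty}\frac{1}{t^{d-1}}\sum_{x\neq {\bf 0}}f(x)\PP[t<T_x\leq t+h]=hd\int_{\bf B}f(z)\,dz .$$
In particular, $\EE|B(t+h)\setminus B(t)|\sim hd\,{\rm vol}({\bf B})\,t^{d-1}$.}

\medskip
The roughness of the interface can be measured by the set $\partial B(t)$ of edges with exactly one endpoint in $B(t)$. Damron, Hanson and Lam (2018) showed that $|\partial B(t)|$ has order $t^{d-1}$ outside a set of times of small density. Bouch (2015) obtained the corresponding order for a time average of the expected perimeter in the Eden model. Theorem 2 removes the exceptional times for the expectation.

\head{Theorem 3.} {\em Assume (\ref{hyp}). There are constants $c,C>0$ such that
$$ct^{d-1}\leq \EE|\partial B(t)|\leq Ct^{d-1}\quad\mbox{for all large }t.$$
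If the passage times are exponential with mean one, then $\EE|\partial B(t)|\sim d\,{\rm vol}({\bf B})\,t^{d-1}$.}

\head{Remark 1.} No curvature or smoothness of ${\bf B}$ is assumed. The theorems concern expectations and give no rate. They do not improve the known bounds on the variance, and we have not proved the conjectured planar order $n^{2/3}$. Some non-lattice condition is necessary in Theorem 1. We do not treat distributions with atoms.

\head{Remark 2.} The proof compares $T_x$ with $T_{x+w}$ by cutting the lattice and inserting a slab. This gives an exact identity for the flow of probability across each time level (Section 5). To evaluate the flow we must show that the slab rarely makes the geodesic jump to a distant competitor. We do this by showing that lowering the times along the geodesic costs almost no probability (Section 4). Otherwise there would be exponentially many nearly optimal points, and Section 3 excludes that.

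Removing a layer of the lattice was used by Gou\'er\'e (2014) to study the monotonicity of $\EE a_{0,n}$. Local modifications along geodesics go back to van den Berg and Kesten (1993), and Lemma 2 is a greedy lattice animal bound as in Cox, Gandolfi, Griffin and Kesten (1993). The self-improving inequality in Lemma 5 was suggested by the work of Junk and Lacoin (2024) on directed polymers. The alternative in Lemma 9 was suggested by the exponential densities in Ruzmaikina and Aizenman (2005). We do not use the recent results on planar limit shapes of OpenAI (2026) and Janjigian, Rassoul-Agha and Sepp\"al\"ainen (2026).

\section{Preliminaries.}

We write $|x|$ for the maximum norm, $D_L(y)=\{z:|z-y|\leq L\}$, and $\bar\mu=\mu(1,0,\dots,0)$. An edge is in a set if both its endpoints are. The constants $c,C>0$ may change from line to line.

Let $r$ be the left endpoint of the support of $F$, and let $p_c$ be the critical probability of bond percolation. Fix $m_0<m_1$ with $F(m_0)>0$ and $F(m_0)+1-F(m_1)<p_c$. Call $e$ {\em moderate} if $t(e)\in(m_0,m_1]$. Proposition 5.8 of Kesten (1986), applied to the indicators of moderate edges, gives $\theta>0$ such that
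\begin{equation}\label{kes}
\PP\left[\begin{array}{c}\mbox{some self-avoiding path from ${\bf 0}$ with $n$ edges}\\ \mbox{has fewer than $\theta n$ moderate edges}\end{array}\right]\leq Ce^{-cn}.
\end{equation}
Outside this event all those paths have time at least $\lambda n$, where $\lambda=r+\theta(m_0-r)>r$. In particular $\mu(x)\geq\lambda|x|_1$.

Suppose that $F(0)<p_c$ and that the minimum of $d$ independent passage times has a finite second moment. Both conditions follow from (\ref{hyp}). Damron and Kubota (2016) proved that under them
\begin{align}
&\PP\big[T_x\leq \EE T_x-s|x|^{1/2}\big]\leq Ce^{-cs^2}\quad(s\geq0),\label{dk1}\\
&\mu(x)\leq \EE T_x\leq\mu(x)+C|x|^{2/3}.\label{dk2}
\end{align}
(Their error term in (\ref{dk2}) is smaller.) We also need a crude upper tail.

\head{Lemma 1.} {\em If $|x|\leq n$, then $\PP[|T_x-\mu(x)|>n^{39/40}]\leq Cn^{-9/8}$.}

\head{Proof.} The lower tail follows from (\ref{dk1}) and (\ref{dk2}). Put $L=\lceil n^{1/10}\rceil$ and $m=\lceil|x|/L\rceil$. Let $y_i$ be a vertex nearest to $ix/m$, and let $\hat T_i$ be the passage time from $y_i$ to $y_{i+1}$ inside $D_{L^2}(y_i)$. These two vertices are joined in the box by four edge-disjoint paths of length at most $CL$. Hence $\PP[\hat T_i>sL]\leq Cs^{-4}$ and $\|\hat T_i\|_3\leq CL$.

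By this and (\ref{kes}), the geodesic between them leaves the box with probability at most $CL^{-4}$. H\"older's inequality and (\ref{dk2}) now give $\sum_i\EE\hat T_i\leq\mu(x)+Cn^{29/30}$.

Split the indices into $CL$ residue classes, within each of which the $\hat T_i$ are independent. The Marcinkiewicz--Zygmund inequality gives $\|\sum_i(\hat T_i-\EE\hat T_i)\|_3\leq CL\sqrt n\leq Cn^{3/5}$. Since $T_x\leq\sum_i\hat T_i$, Markov's inequality completes the proof. $\Box$

\head{Lemma 2.} {\em For each $y$ let ${\cal G}_y$ be an event of probability at most $p\in(0,1]$, determined by the edges in $D_L(y)$. Let $n\geq p^{-1/d}$. Outside an event of probability $CL^d\exp(-np^{1/d})$, every self-avoiding path from ${\bf 0}$ with at most $n$ edges has at most $CL^dp^{1/d}n$ vertices $y$ for which ${\cal G}_y$ occurs.}

\head{Proof.} Tile the lattice by cubes of side $b=\lfloor p^{-1/d}\rfloor$, and put $m=\lceil n/b\rceil$. Looking at a path every $b$ steps shows that it lies in one of at most $3^{dm}$ sets, each a union of at most $3^d(m+1)$ cubes.

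Fix such a set and a residue class modulo $2L+1$. The events indexed by their intersection are independent, and the number $X$ that occur satisfies $\EE e^X\leq e^{Cm}$, because $b^dp\leq1$. For a large $C'$, a union bound shows that $X\leq C'm$ for all sets and classes, outside probability $(2L+1)^de^{-m}$. Finally, $np^{1/d}\leq m\leq 4np^{1/d}$. $\Box$

\medskip
Put $q=d(d+2)$, and let $\Sigma_L(y)$ be the total time of the edges in $D_L(y)$. Call $y$ {\em $L$-regular} if
$$T(y,y+u)\geq\mu(u)-L^{2/3}\quad\mbox{for all }|u|\leq L.$$
Call $y$ {\em $L$-normal} if in addition $\Sigma_L(y)\leq L^q$ and every self-avoiding path from $y$ with $L$ edges has at least $\theta L$ moderate edges.

\head{Lemma 3.} {\em Let $n\geq L^{d+1}$. Outside an event of probability $CL^d\exp(-n/L^{d+1})$, every self-avoiding path from ${\bf 0}$ with at most $n$ edges has at most $Cn/L$ vertices that are not $L$-normal.}

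\head{Proof.} Take $C_1$ with $\lambda C_1\geq d\bar\mu$. If $y$ is not regular, then either a path with at most $C_1L$ edges shows this, or some self-avoiding path from $y$ with $C_1L$ edges has time less than $\lambda C_1L$. So the event that $y$ is not normal is contained in an event determined by $D_{C_1L}(y)$. By (\ref{kes})--(\ref{dk2}) and Markov's inequality, that event has probability at most $CL^{-d(d+1)}$. Apply Lemma 2. $\Box$

\section{Planting a fast path.}

For $k\geq0$ let
$$\Gamma(k)=\liminf_{|x|\to\infty}\frac1{|x|}\log\EE e^{k(\mu(x)-T_x)}.$$
By Jensen's inequality and (\ref{dk2}), $\Gamma\geq 0$. By H\"older's inequality, $\Gamma(k)/k$ is nondecreasing. Write $T^{in}$ for passage times inside the box under discussion.

\head{Lemma 4.} {\em Suppose $\Gamma(K)>0$ and $K'>K$. There is $\eps>0$ such that, for all large $L$ and all $|u|=L$, in the box $D_L({\bf 0})$,
$$\PP[T^{in}({\bf 0},u)\leq\mu(u)-\eps L]\geq e^{-K'\eps L}.$$}

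\head{Proof.} Choose $c_1>0$ with $\Gamma(K)>2c_1$, and let $|v|=n$ be large. Since $\mu(v)-T_v\leq Cn$, there is an integer $z(v)\leq Cn$ with
$$\PP[T_v\leq\mu(v)-z(v)]\geq 2e^{-Kz(v)+c_1n}.$$
Necessarily $z(v)\geq c_1n/K$. By (\ref{kes}) and Lemma 1, there is an integer $b=b(K)$ with the following two properties. With probability at least $e^{-Kz(v)}$, some path from ${\bf 0}$ to $v$ with at most $bn$ edges has time at most $\mu(v)-z(v)$; call it {\em fast}. With probability at least $1/2$, some such path has time at most $\mu(v)+o(n)$; call it {\em ordinary}.

Put $\eps=c_1/(8K)$, and take $\delta\in(0,1)$ with $K(1+3\delta)<K'$. Fix a large integer $N$, and let $y_i$ be a vertex nearest to $iu/N$. Join $y_0,y_1,\dots$ by fast paths until the sum of the corresponding $z$'s first exceeds $(1+\delta)\eps L$. This takes at most $N/2+1$ paths. If $N$ is large, the sum is then at most $(1+2\delta)\eps L$. Continue with ordinary paths up to $y_{N-2b}$. Finish with a fixed shortest lattice path, whose time is at most $CbL/N$ with probability at least $1/2$.

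All these paths lie in $D_L({\bf 0})$. Their total time is at most
$$\mu(u)-(1+\delta)\eps L+CbL/N+o(L)\leq\mu(u)-\eps L.$$
The events involved are decreasing. By Harris' inequality their intersection has probability at least $2^{-N}e^{-K(1+2\delta)\eps L}\geq e^{-K'\eps L}$. $\Box$

\medskip
Fix $x$ and a box $D_L(y)$ containing neither ${\bf 0}$ nor $x$. Let $T^{out}$ denote passage times that use no edge of the box. Put $Y=T^{out}({\bf 0},x)$, so that $T_x\leq Y$, and
$$\Phi=\min_{|u|=L}\big[T^{out}({\bf 0},y+u)+\mu(u)\big]+\min_{|v|=L}\big[T^{out}(y+v,x)+\mu(v)\big].$$
The minimizing pair $(u,v)$, chosen by a fixed rule, is the {\em type} of $y$. The type, $Y$ and $\Phi$ depend only on edges outside the box. Splitting a path at its first and last visits to the box gives
\begin{equation}\label{reg}
T_y+T(y,x)\geq\Phi-2L^{2/3}\quad\mbox{if $y$ is $L$-regular.}
\end{equation}
With $\eps$ as in Lemma 4, let
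$${\cal E}_{uv}(y)=\{T^{in}(y,y+u)\leq\mu(u)-\eps L,\ T^{in}(y,y+v)\leq\mu(v)-\eps L\}.$$
By Harris' inequality its probability $p_{uv}$ is at least $e^{-2K'\eps L}$. Moreover,
\begin{equation}\label{plant}
T_x\leq\Phi-2\eps L\quad\mbox{if $y$ has type $(u,v)$ and ${\cal E}_{uv}(y)$ occurs.}
\end{equation}
Whenever $T_x<Y$, the geodesic from ${\bf 0}$ to $x$ meets the box.

\head{Lemma 5.} {\em $\Gamma(k)>0$ for every $k>0$.}

\head{Proof.} Require all times on one shortest lattice path to be at most $(r+\lambda)/2$. Since $\mu(x)\geq\lambda|x|_1$, this shows that $\Gamma(k)>0$ for large $k$. So $k^*=\sup\{k:\Gamma(k)=0\}$ is finite. Suppose $k^*>0$, and choose
$$k<k_1<k^*<K<K'\quad\mbox{with}\quad k>K'(1-1/d).$$
Let $x\to\infty$ along a sequence on which $\log\EE e^{k_1(\mu(x)-T_x)}=o(|x|)$. Let ${\bf Q}$ be the probability measure with density proportional to $e^{-kT_x}$. By H\"older's and Jensen's inequalities,
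$${\bf Q}[A]\leq e^{o(|x|)}\PP[A]^{1-k/k_1},\qquad {\bf Q}[T_x>\mu(x)+|x|]\leq e^{-k|x|+o(|x|)}.$$
Fix a large $L$. Outside an event of exponentially small ${\bf Q}$-probability, the geodesic $\gamma$ from ${\bf 0}$ to $x$ has at most $C|x|$ edges, and the conclusions of Lemmas 2 and 3 apply to it.

Below we sum over those $|y|\leq C|x|$ whose boxes avoid ${\bf 0}$ and $x$. By Lemma 3 there is a type $(u,v)$ with
$$\sum_y{\bf Q}[y\in\gamma,\ y\mbox{ is regular and of type }(u,v)]\geq c|x|L^{-2d}.$$
On the event in this sum, (\ref{reg}) gives $Y\geq T_x\geq\Phi-2L^{2/3}$. Condition on the edges outside the box and use (\ref{plant}). We obtain
\begin{multline*}
{\bf Q}[{\cal E}_{uv}(y),\ \gamma\mbox{ meets }D_L(y)]\\
\geq p_{uv}\,e^{2k(\eps L-L^{2/3})}\,{\bf Q}[y\in\gamma,\ y\mbox{ is regular and of type }(u,v)].
\end{multline*}
Apply Lemma 2 to the events $\bigcup_{y\in D_L(z)}{\cal E}_{uv}(y)$. It shows that the left side, summed over $y$, is at most $L^Cp_{uv}^{1/d}|x|+o(|x|)$. Therefore
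$$p_{uv}^{1-1/d}e^{2k(\eps L-L^{2/3})}\leq L^C.$$
Since $p_{uv}\geq e^{-2K'\eps L}$ and $k>K'(1-1/d)$, this is false for large $L$. $\Box$

\section{Changing the times along a geodesic.}

From now on fix $w\in\ZZ^d\setminus\{{\bf 0}\}$; constants may depend on it. Let $x_0$ be a vertex and $R=|x_0|$. Let $\rho$ be a {\em supporting functional} at $x_0$, that is, a linear function with $\rho\leq\mu$ and $\rho(x_0)=\mu(x_0)$. Put
$${\cal X}=\{x_0+nw:|n|\leq R^{49/50}\}.$$
For an interval $I$ and a random variable $X$ that may depend on $x$, define
$$\MM_I[X]=\sum_{x\in{\cal X}}\EE[X;\,T_x\in I],\qquad U(I)=\MM_I[1],\qquad \Xi=1+\sup_sU([s,s+1]).$$
Thus $U(I)\leq(|I|+1)\Xi$. We shall prove that $\Xi$ is bounded only in Section 6. Until then, errors are measured in units of $\Xi$.

``For large $R$'' means for $R$ above a threshold that depends on the parameters already chosen, but not on $x_0$, $\rho$ or the position of $I$. An event is {\em negligible} if its probability is $o(1/R)$, uniformly in $x\in{\cal X}\cup({\cal X}\pm w)$. Such events contribute $o(1)$ to $U(I)$.

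Fix $\Lambda$ with $\lambda\Lambda>3d\bar\mu$. By (\ref{kes}), outside probability $Ce^{-cR}$, every self-avoiding path from ${\bf 0}$ with time at most $3\mu(x_0)$ has at most $\Lambda R$ edges. By Lemma 1, outside a negligible event the geodesic to $x$ has at most $\Lambda R$ edges and
\begin{equation}\label{eff}
T_x\leq\rho(x)+CR^{49/50}.
\end{equation}

We first count nearly optimal points. Let ${\cal N}(L,Z)$ be the set of $L$-regular vertices $y$ with $|y|\leq\Lambda R$, $\Sigma_L(y)\leq2L^q$ and $T_y+T(y,x)\leq T_x+Z$.

\head{Lemma 6.} {\em For every $k>0$ there is $\eps_1>0$ with the following property. If $L$ is large and $Z=\eps_1L$, then for large $R$ and all $s\leq2\mu(x_0)$,
$$\MM_{[s,s+1]}\big[|{\cal N}(L,Z)|\big]\leq e^{kZ}R\,\Xi.$$}

\head{Proof.} By Lemma 5 we may use Lemma 4 with $K'=k/3$. Let $\eps_1$ be the resulting $\eps$. The $O(L^d)$ vertices whose boxes contain ${\bf 0}$ or $x$ contribute $O(L^d)\Xi$.

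Let $y$ be any other vertex, and suppose $y\in{\cal N}(L,Z)$ and $T_x\in[s,s+1]$. By (\ref{reg}) and the bound $T_x\leq\Phi+\Sigma_L(y)$,
\begin{equation}\label{out}
\Phi-2L^{2/3}\leq Y+Z\quad\mbox{and}\quad|\Phi-s|\leq3L^q.
\end{equation}
The event (\ref{out}) depends only on edges outside the box. Given these edges, the event ${\cal E}_{uv}(y)$ corresponding to the type of $y$ has probability at least $e^{-2kZ/3}$. When both events occur, $T_x\leq\Phi-2Z<Y$. The geodesic then meets the box, so $T_x\geq\Phi-CL$. Hence
$$\PP[y\in{\cal N},\ T_x\in[s,s+1]]\leq e^{2kZ/3}\,\PP[\mbox{the geodesic meets }D_L(y),\ |T_x-s|\leq4L^q].$$
Outside probability $Ce^{-cR}$, a geodesic with this time meets at most $CL^dR$ of the boxes. Summing over $y$ and $x$ gives the bound $Ce^{2kZ/3}L^{d+q}R\,\Xi$. This suffices for large $L$. $\Box$

\head{Slack.} Let $\gamma=(\gamma_0,\dots,\gamma_N)$ be a self-avoiding path from ${\bf 0}$ to $x$. Let $\tau_l$ be the time of its edge number $l$, which joins $\gamma_l$ to $\gamma_{l+1}$, and put $S_l=\tau_0+\dots+\tau_{l-1}$. For $i<j$, let $b(i,j)$ be the least time of a path from $\gamma_i$ to $\gamma_j$ that uses no edge of $\gamma$. The {\em slack} of the pair $(i,j)$ is
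$$\sigma(i,j)=b(i,j)-(S_j-S_i).$$
The pair {\em covers} the edges $i,\dots,j-1$. Splitting any path at its visits to $\gamma$ shows the following:
\begin{equation}\label{pot}
\begin{array}{c}\mbox{if }|\varphi_i-\varphi_j|\leq\min(b(i,j),S_j-S_i)\mbox{ for all }i<j,\\ \mbox{then }T(\gamma_i,\gamma_j)\geq|\varphi_i-\varphi_j|\mbox{ for all }i<j.\end{array}
\end{equation}
In particular, $\gamma$ is the geodesic if and only if all slacks are nonnegative. Lowering an edge of $\gamma$ by $z$ adds $z$ to the slack of each pair covering it and changes no other slack.

\head{Moves.} A {\em state} is a quadruple $(x,\gamma,l,\omega)$. Here $x\in{\cal X}$, $\gamma$ is a path as above with $N\leq\Lambda R$, $0\leq l\leq N$, and $\omega$ is a configuration of times. The {\em mass} of a set ${\cal A}$ of states is
$$\|{\cal A}\|=R^{-1}\sum_{x,\gamma,l}\PP[\omega:(x,\gamma,l,\omega)\in{\cal A}].$$
Let $\nu_I({\cal P})$ be the mass of the states in which $\gamma$ is the geodesic, $T_x\in I$, and $l$ has property ${\cal P}$. Always $\nu_I({\cal P})\leq C(|I|+1)\Xi$.

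A {\em move} changes the times on a set $E$ of edges of $\gamma$ and leaves everything else fixed. We measure moves out of a state by summing over $E$ and integrating the new values against $F^{\otimes E}$. We measure moves into a state in the same way, integrating the old values. Exchanging old and new values preserves $\PP\otimes F^{\otimes E}$.

Now give nonnegative weights to some moves from ${\cal A}$ to ${\cal B}$. If the total weight out of each state of ${\cal A}$ is at least $a$, and the total weight into each state of ${\cal B}$ is at most $a'$, then
\begin{equation}\label{move}
a\|{\cal A}\|\leq a'\|{\cal B}\|.
\end{equation}
This remains true if, in both masses, each state is given an extra factor depending only on $\gamma$.

Fix compact intervals $A_0,A_1\subset[0,m_0]$ of positive $F$-measure with $\max A_0<\min A_1$. To {\em lower} an edge is to move its time from $A_1$ to $A_0$, and to {\em raise} it is the reverse. The change lies in an interval $[z_-,z_+]$ with $z_->0$. Put $c_2=\theta F(A_1)/2$. A block of $\ell$ consecutive edges of $\gamma$ is {\em rich} if at least $c_2\ell$ of them have times in $A_1$. A block that does not fit inside $\gamma$ is not rich.

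\head{Lemma 7.} {\em Given $\eps$ and $J$, the following holds for each large $\ell$. For large $R$ and $|I|\leq J$,
$$\nu_I(\mbox{the block of $\ell$ edges starting at $l$ is not rich})\leq\eps\,\Xi.$$}

\head{Proof.} By Lemma 3, blocks with fewer than $\theta\ell$ moderate edges contribute at most $C(J+1)\Xi/\ell+o(1)$.

For the other blocks, fix $x,\gamma,l$. Condition on the set $E$ of edges in the block with times in $A_1\cup(m_0,m_1]$, and on all times outside $E$. We may assume $|E|\geq\theta\ell$. The event that $\gamma$ is the geodesic is decreasing in the times on $E$. The event that the block is not rich is increasing and has conditional probability at most $e^{-c\ell}$. Under the conditioning, $T(\gamma)$ varies by at most $m_1\ell$. By Harris' inequality these blocks contribute at most $Ce^{-c\ell}(J+2m_1\ell+1)\Xi$. $\Box$

\medskip
Given $Z$, call a pair {\em tight} if its slack is at most $Z$. Call $l$ {\em $L$-marked} if some tight pair $(i,j)$ satisfies
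$$l-2L\leq i\leq l-L,\ \ j\geq l,\qquad\mbox{or}\qquad l+L\leq j\leq l+2L,\ \ i\leq l.$$

\head{Lemma 8.} {\em Given $Z,\eps,J$ and $L_0$, there is a finite set of integers $L\geq L_0$ with the following property. For large $R$ and each $|I|\leq J$, one of them satisfies $\nu_I(l\mbox{ is $L$-marked})\leq\eps\,\Xi$.}

\head{Proof.} Put $m=\lceil(Z+1)/z_-\rceil$. Enlarge $L_0$ so that $c_2L_0\geq2m$ and Lemma 7 holds with $\eps/4$ for all $\ell\geq L_0$. Consider $L=3^nL_0$ for $n\geq0$.

Let ${\cal A}_L$ consist of the states in which $\gamma$ is the geodesic, $T_x\in I$, $l$ is $L$-marked in the first way, and the block $[l-3L,l-2L)$ is rich. Lower any $m$ edges of that block, giving each move weight one. The outgoing weight is at least $\binom{\lceil c_2L\rceil}{m}F(A_0)^m$, and the incoming weight is at most $\binom Lm$. Their ratio is bounded below uniformly in $L$.

After the move, $\gamma$ is still the geodesic and $l$ is still $L$-marked in the first way. But no pair with $i\leq l-3L$ and $j\geq l$ is tight. Consequently the images for different $L$ are disjoint. They all have $T_x\in I+[-mz_+,0]$. By (\ref{move}), $\sum_L\|{\cal A}_L\|\leq C'\Xi$, where $C'$ does not depend on $R$ or $I$.

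The same argument applies to the second way of being marked. Among a sufficiently large fixed number of values of $L$, one therefore makes the two masses together at most $\eps\,\Xi/3$. Lemma 7 accounts for the blocks that are not rich. $\Box$

\medskip
We come to the main estimate. Given $L$ and $\ell$, call a pair $(i,j)$ {\em short} if $j-i<2L$, and {\em long} otherwise. A value in $A_1$ is {\em admissible} for an edge of $\gamma$ if, when the edge is given this value, all short pairs covering it have nonnegative slack.

The {\em window} at $l$ is the index interval $[l,l+3\ell]$. It consists of three blocks of $\ell$ edges. Let $n_1$ be the number of edges in the middle block with times in $A_1$, and put
$$\alpha_\downarrow=n_1F(A_0),\qquad \alpha_\uparrow=\sum_eF(\mbox{admissible values for }e).$$
The sum is over edges of the middle block with times in $A_0$. Thus $\alpha_\downarrow$ measures the ways to lower one edge, and $\alpha_\uparrow$ the ways to raise one edge while respecting the short pairs. Changing the time of one edge of $\gamma$ changes $\alpha_\uparrow$ by at most $4L$. The window is {\em $\eta$-free} if its three blocks are rich and $\alpha_\uparrow\leq(1+\eta)\alpha_\downarrow$.

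\head{Lemma 9.} {\em Given $\eta,\eps\in(0,1)$, $J$ and $m_*$, there is a finite set of pairs $(L,\ell)$ with the following property. For large $R$ and each $|I|\leq J$, one of them satisfies both of the following.

(i) $\nu_I(\mbox{the window at $l$ is not $\eta$-free})\leq\eps\,\Xi$.

(ii) Let $m\leq m_*$. Let ${\cal A}$ be a set of states in which $\gamma$ is the geodesic and the window is $\eta$-free. If ${\cal B}$ contains every state obtained from ${\cal A}$ by lowering $m$ edges of the middle block, then $\|{\cal A}\|\leq(1+3\eta)^m\|{\cal B}\|$.}

\head{Proof.} We first show that (ii) holds whenever $\ell/L$ is large. Give each move the weight $m!/\alpha_\downarrow^m$, computed before the move. The outgoing weight is at least $(1-m/n_1)^m$.

All preimages of a given state have the same $\alpha_\downarrow$. Each old value is admissible in the new state, because $\gamma$ was the geodesic before the move. Writing $\alpha_\uparrow'$ for the value in the new state, the incoming weight is thus at most $(\alpha_\uparrow'/\alpha_\downarrow)^m$. If there is any preimage, then
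$$\alpha_\uparrow'\leq(1+\eta)\alpha_\downarrow+4Lm\leq(1+2\eta)\alpha_\downarrow,$$
since $n_1\geq c_2\ell$. Now (\ref{move}) gives (ii).

For (i), choose parameters in the following order. Apply Lemma 6 with $k=\log(1+\eta/2)/(2z_+)$. Take a large scale $L_1$ in that lemma, and put $Z=\eps_1L_1$ and $m=\lfloor Z/z_+\rfloor$. Take an integer $n_*$, large in terms of $m,m_*$ and $\eta$. Finally take $L$ from Lemma 8, with a large $L_0$ and with accuracy $\eps/(10(3n_*+5))$, and put $\ell=n_*L$. We may assume $I+[0,Z]\subset(-\infty,2\mu(x_0)]$, since otherwise $U(I)=o(1)$.

We discard three kinds of windows.
\begin{itemize}
\item Windows with a block that is not rich. Their mass is small by Lemma 7.
\item Windows in which fewer than $\ell/2$ of the vertices $\gamma_i$, $l+\ell\leq i<l+2\ell$, are $L_1$-normal. By Lemma 3 their mass is at most $C(J+1)\Xi/L_1+o(1)$.
\item Windows containing an endpoint of a long tight pair. Such an endpoint produces at least $L$ marked indices within distance $2L$. So the number of these windows is at most $3n_*+5$ times the number of marked indices.
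\end{itemize}
With our choices, the total mass discarded is at most $\eps\,\Xi/2$.

Let ${\cal A}$ be the set of remaining states in which $\gamma$ is the geodesic, $T_x\in I$ and $\alpha_\uparrow>(1+\eta)\alpha_\downarrow$. Raise $m$ edges of the middle block, at mutual distances at least $2L$, to admissible values. Give each move the weight $m!/\alpha_\downarrow^m$. The outgoing weight is at least
$$\big((\alpha_\uparrow-4Lm)/\alpha_\downarrow\big)^m\geq(1+\eta/2)^m.$$
The incoming weight is at most $(1+m/n_1)^m\leq2$.

Consider a state after the move. The total increase is at most $Z$. A short pair covers at most one raised edge, so its slack is still nonnegative. A long pair that covers a raised edge and has an endpoint in the window was not tight, so its slack is also nonnegative. Hence only pairs with $i\leq l$ and $j\geq l+3\ell$ can have negative slack, and that slack is at least $-Z$.

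Take $l+\ell\leq i_0<l+2\ell$, and put $\varphi_i=-|S_i-S_{i_0}|$, using the new times. The two outer blocks are rich, so each has time at least $Z$ if $L_0$ is large. For a pair with $i\leq l$ and $j\geq l+3\ell$, it follows that
$$|\varphi_i-\varphi_j|=S_j-S_i-2\min(S_{i_0}-S_i,\,S_j-S_{i_0})\leq b(i,j).$$
For all other pairs, $|\varphi_i-\varphi_j|\leq S_j-S_i\leq b(i,j)$. By (\ref{pot}), $\gamma$ is now the geodesic from ${\bf 0}$ to $y=\gamma_{i_0}$ followed by the geodesic from $y$ to $x$.

The new $T_x$ is at least the old one and lies in $I+[0,Z]$. Raising preserves regularity. So $y\in{\cal N}(L_1,Z)$ whenever $y$ was $L_1$-normal before the move.

Fix the new configuration. Almost surely $y$ determines $\gamma$ and $i_0$, and then leaves at most $\ell$ choices of $l$. Each $(\gamma,l)$ in the image has at least $\ell/2$ such vertices $y$. Thus the image contains at most $2|{\cal N}(L_1,Z)|$ pairs $(\gamma,l)$. By (\ref{move}) and Lemma 6,
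$$\|{\cal A}\|\leq4(1+\eta/2)^{-m}(J+Z+1)e^{kZ}\,\Xi.$$
By the choice of $k$, this is at most $\eps\,\Xi/2$ if $L_1$ is large. $\Box$

\medskip
Lemma 9 has two consequences. The first says that $U$ cannot drop when an interval is moved to the left.

\head{Lemma 10.} {\em Given $h,\zeta,\delta,\eps>0$, for large $R$ and all $s$,
$$U((s,s+h))\leq U((s-\zeta-\delta,\ s+h-\zeta+\delta))+\eps\,\Xi.$$}

\head{Proof.} Since $F$ is continuous, its support contains points $a<b<m_0$ with $b-a<\delta/2$. Choose $m\geq1$ with $|m(b-a)-\zeta|\leq\delta/2$. Take $A_0$ and $A_1$ to be such short intervals around $a$ and $b$ that lowering $m$ edges always lowers the total by an amount within $\delta$ of $\zeta$.

Use Lemma 9 with $I=(s,s+h)$, giving each state the extra factor $R/(N+1)\leq2$. With this factor, the states with $\gamma$ the geodesic and $T_x\in I$ have total mass $U(I)-o(1)$. By (i), we may keep only the free windows at an arbitrarily small cost in units of $\Xi$. By (ii), their mass is at most $(1+3\eta)^m$ times the $U$-measure of the interval on the right side. Take $\eta$ small. $\Box$

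\medskip
The second says that close competitors rarely avoid a long piece of the geodesic. Call $l$ {\em $(K,\ell')$-tied} if $\sigma(i,j)\leq K$ for some $i\leq l$ and $j\geq l+\ell'$.

\head{Lemma 11.} {\em Given $K$ and $\eps$, for each large $J$ there is $\ell'$ such that, for large $R$ and $|I|=J$,
$$\nu_I(l\mbox{ is $(K,\ell')$-tied})\leq\eps J\,\Xi.$$}

\head{Proof.} Fix $A_0,A_1$ and a large $n$. Choose $m^{(1)}<\dots<m^{(n)}=m_*$ so that the intervals $[m^{(i)}z_-,\,K+m^{(i)}z_+]$ are disjoint. Let $J\geq m_*z_++1$. Apply Lemma 9 with $(1+3\eta)^{m_*}\leq2$ and accuracy $\eps/2$. Take $\ell'$ larger than $3\ell$ for every pair in the resulting finite set.

Put $G=\min\{\sigma(i,j):i\leq l,\ j\geq l+3\ell\}$. If $l$ is tied, then $G\leq K$. Lowering edges of the middle block adds exactly the amount lowered to $G$. Starting from free windows with $G\leq K$, the images for the $n$ values of $m$ are therefore disjoint. All of them have $T_x\in I+[-J,0]$. By (ii),
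$$n\,\nu_I(\mbox{the window is free and }G\leq K)\leq CJ\,\Xi.$$
Take $n$ large and use (i). $\Box$

\section{Inserting a slab.}

In this section $\gamma$ is the geodesic from ${\bf 0}$ to $x$, and $\rho(y)$ is called the {\em height} of $y$. Adjacent vertices differ in height by at most $\bar\mu$. Put $c_0=\lambda/8$. An index $l$ is {\em $L$-steady} if
$$\frac{\rho(\gamma_j)-\rho(\gamma_l)}{j-l}\geq c_0\quad\mbox{whenever }0\leq j\leq N\mbox{ and }|j-l|\geq L.$$

\head{Lemma 12.} {\em There is $\delta_0>0$ such that, outside a negligible event, for every $L\geq1$ at most $CRL^{-\delta_0}$ indices are not $L$-steady.}

\head{Proof.} Outside a negligible event we have $N\leq\Lambda R$, (\ref{eff}), and the conclusion of Lemma 3 for all $L\leq R^{1/(4d)}$. For such $L$, put
$$\delta_l=T(\gamma_l,\gamma_{l+L})-\rho(\gamma_{l+L}-\gamma_l).$$
By (\ref{eff}), $\sum_l\delta_l\leq CLR^{49/50}+CL^2$. Always $\delta_l\geq-\bar\mu L$, and $\delta_l\geq-L^{2/3}$ if $\gamma_l$ is normal. Hence
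$$\sum_l\delta_l^+\leq C\big(LR^{49/50}+RL^{2/3}\big).$$
Call the block $[l,l+L]$ {\em bad} if it gains height less than $\lambda L/2$. If it is bad and $\gamma_l$ is normal, then $\delta_l\geq\lambda L/2$. So there are at most $CRL^{-1/50}$ bad blocks.

Fix $\vartheta>0$ with $(1-\vartheta)\lambda/2-\vartheta\bar\mu\geq\lambda/4$. Apply the Hardy--Littlewood maximal inequality in each residue class modulo $L$. It shows that all but $CRL^{-1/50}$ indices $l$ have the following property: for every $n$, at most $\vartheta n$ of the $n$ consecutive blocks after $l$ are bad, and likewise before $l$. These $n$ blocks then gain height at least $n\lambda L/4$. So $l$ is $CL$-steady.

Steadiness is monotone in $L$ and holds vacuously for $L>\Lambda R$. The lemma follows with $\delta_0=1/(200d)$. $\Box$

\head{The coupling.} Put $g=10\bar\mu+2\mu(w)$, and fix a height $\xi$. Let the {\em left} region be $\{\rho\leq\xi\}$, the {\em slab} be $\{\xi<\rho<\xi+g\}$, and the {\em right} region be $\{\rho\geq\xi+g\}$. We build a configuration $\omega'$ from $\omega$ as follows. Keep the times in the left region, and translate the times in the right region by $w$. The remaining edges are those with an endpoint in the {\em new slab} $\{\xi<\rho<\xi+g+\rho(w)\}$. Give them fresh independent times.

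Then $\omega'$ has law $\PP$, and it is independent of the times of $\omega$ on edges touching the old slab. Let $\gamma'$ be the geodesic from ${\bf 0}$ to $x+w$ in $\omega'$, let $T'$ be its time, and put $\Delta=T'-T_x$.

For a large constant $H$, to be chosen later, put $M=\lfloor\mu(x_0)/(2H)\rfloor$. We take $\xi$ independent of everything else and uniform on $[\xi_0,\xi_0+MH]$, where $\xi_0=\mu(x_0)/4$. For large $R$ this interval has length at least $cR$, with $c$ independent of $H$. Expectations now include $\xi$ and the fresh times.

Two vertices of either slab at bounded distance are joined inside that slab by a path of bounded length. To see this, use the coordinate direction in which $|\rho|$ is largest. Move to the middle height along this direction, and use it to correct the height while changing the other coordinates.

We can therefore {\em repair} $\gamma$ into a walk from ${\bf 0}$ to $x+w$ in $\omega'$. Keep its left edges and translate its right edges. Send each of its vertices in the old slab to a nearby vertex of the new slab. Replace each edge touching the old slab by a bounded path of fresh edges whose interior vertices lie in the new slab. Let $W$ be the total time of these fresh paths. In the same way, repair $\gamma'$ into a walk from ${\bf 0}$ to $x$ in $\omega$, at a cost $W'$. Then
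\begin{equation}\label{rep}
-W'\leq\Delta\leq W.
\end{equation}

Let $n_\xi$ be the number of edges of $\gamma$ touching the slab. If the slab contains an $L$-steady vertex of $\gamma$, then $n_\xi\leq CL$. Each vertex lies in the slab for a set of $\xi$ of length $g$. So Lemma 12 shows that, for $\omega$ outside a negligible event,
$$\EE[n_\xi;\,n_\xi>CL\mid\omega]\leq CL^{-\delta_0},\qquad \PP[n_\xi\geq2^i\mid\omega]\leq C2^{-i(1+\delta_0)}.$$
Each fresh edge is used a bounded number of times. Thus, if $V_n$ is a sum of $n$ independent passage times,
\begin{equation}\label{dom}
\PP[W>z\mid\omega]\leq G(z):=C\sum_{i\geq0}2^{-i(1+\delta_0)}\PP[CV_{C2^i}>z].
\end{equation}
The function $G$ is nonincreasing, and it is integrable on $[0,\infty)$ because $\EE t(e)<\infty$. The same bound holds for $W'$ given $\omega'$.

Put $\eps_K=\sum_{i\geq0}G(\max(i,K))$, which tends to $0$ as $K\to\infty$. Decomposing according to the unit interval containing $T_x$ gives, uniformly in $s$,
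\begin{equation}\label{jump}
\sum_{x\in{\cal X}}\PP[T_x\leq s\leq T_x+W,\ W>K]\leq\eps_K\Xi+o(1).
\end{equation}
The set ${\cal X}+w$ has only one point outside ${\cal X}$, so (\ref{jump}) also holds for $(T',W')$.

For an interval $I$, let $\psi_I(s)$ be the length of $I\cap(-\infty,s]$.

\head{Lemma 13.} {\em Given $\eps>0$, the following holds for each large $J$. For large $R$ and $|I|=J$,
\begin{equation}\label{flux}
\sum_{x\in{\cal X}}\big(\EE\psi_I(T_{x+w})-\EE\psi_I(T_x)\big)\geq\rho(w)U(I)-\eps J\,\Xi.
\end{equation}
The same holds with $-w$ in place of $w$.}

\head{Proof.} We make no assumption on the sign of $\rho(w)$, and ${\cal X}$ is unchanged when $w$ is replaced by $-w$. So it suffices to treat $w$. The parameters are chosen in the order $K,L,J,\ell',H,R$, with $J\geq K\geq1$.

{\em Step 1: truncation.} The left side of (\ref{flux}) equals $\sum_x\EE[\psi_I(T_x+\Delta)-\psi_I(T_x)]$. Write each increment as an integral over the levels in $I$ that it crosses. By (\ref{rep}) and (\ref{jump}), the event $|\Delta|>K$ contributes at most $2J\eps_K\Xi+o(1)$ in absolute value.

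If $|\Delta|\leq K$, the increment equals $\Delta\,1\{T_x\in I\}$ unless $T_x$ is within $K$ of an endpoint of $I$. Therefore the left side of (\ref{flux}) is at least
\begin{equation}\label{s1}
\MM_I\big[\Delta\,1\{|\Delta|\leq K\}\big]-C(J\eps_K+K^2)\Xi-o(1).
\end{equation}

{\em Step 2: local cuts.} Call the cut {\em local} if there are indices $i<j$ with the following properties.
\begin{itemize}
\item The path $\gamma$ lies in the left region up to $i$ and in the right region from $j$ on.
\item Between $i$ and $j$ its heights are within $H/4$ of $\xi$.
\item Some path from $\gamma_i$ to $\gamma_j+w$, with heights within $H/4$ of $\xi$, has time at most $S_j-S_i+\Delta$ in $\omega'$.
\end{itemize}
Put $X=\Delta$ if the cut is local, and $X=W$ otherwise. Note that $X\leq W$. We claim that, for $\omega$ outside a negligible event,
\begin{equation}\label{s2}
\EE[X\mid\omega]\geq\rho(w)-o(1).
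\end{equation}

Let $\xi_1$ be uniform on $[\xi_0,\xi_0+H]$, and put $\xi_n=\xi_1+(n-1)H$ for $n\leq M$. Make all $M$ cuts at once, with independent fresh times. Thus the part of $\omega$ between the $n$th slab and the next is translated by $nw$. The resulting configuration has law $\PP$. Let $T^*$ be its passage time from ${\bf 0}$ to $x+Mw$.

At each local cut, replace the piece of $\gamma$ between $i$ and $j$ by a translate of the path in the definition. At every other cut, repair $\gamma$. For large $H$ these changes take place in disjoint ranges of heights, so they are compatible. Hence $T^*\leq T_x+X_1+\dots+X_M$, where $X_n$ is the value of $X$ for the $n$th cut made alone. Taking conditional expectations gives
$$M\,\EE[X\mid\omega]\geq\EE[T^*\mid\omega]-T_x.$$
By (\ref{dk1}) and (\ref{dk2}), $T^*\geq\rho(x+Mw)-R^{2/3}$ outside probability $Ce^{-cR^{1/3}}$. By Markov's inequality, $\EE[T^*\mid\omega]\geq\rho(x+Mw)-2R^{2/3}$ outside a negligible event. Together with (\ref{eff}) this proves (\ref{s2}).

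{\em Step 3: good cuts are local.} Put $L_1=\lceil\max(L,2g/c_0)\rceil$, and fix an integer $L_2>\max(L_1,(\bar\mu L_1+3g)/c_0)$. Call the cut {\em good} if all of the following hold.

(a) $W\leq K$ and $W'\leq K$.

(b) The path $\gamma$ has an $L$-steady index in the old slab, and $\gamma'$ has one in the new slab. Let $l$ and $l'$ be the first such indices.

(c) Neither $l-L_2-\ell'$ nor $l+L_2$ is $(2K,\ell')$-tied for $\gamma$.

Suppose the cut is good. The repair $\pi$ of $\gamma'$ has time at most $T'+K\leq T_x+2K$ in $\omega$. If $\pi$ avoided the vertices of $\gamma$ with indices in $[n,n+\ell']$, it would contain a detour from an index below $n$ to one above $n+\ell'$. The slack of that pair would be at most $2K$. By (c), $\pi$ therefore visits vertices $\gamma_i$ and $\gamma_j$ with
$$l-L_2-\ell'\leq i\leq l-L_2,\qquad l+L_2\leq j\leq l+L_2+\ell'.$$

Since $l$ is steady, $\gamma$ lies in the left region up to $i$ and in the right region from $j$ on. Moreover,
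$$\rho(\gamma_i)<\xi-\bar\mu L_1,\qquad\rho(\gamma_j+w)>\xi+2g+\bar\mu L_1.$$
The repair adds no vertices outside the slab. Hence $\gamma_i$ and $\gamma_j+w$ lie on $\gamma'$. Since $l'$ is steady, the first is visited before index $l'-L_1$, and $\gamma'$ stays in the left region until then. Likewise the second is visited after $l'+L_1$, and from then on $\gamma'$ stays in the translated right region.

The two paths from ${\bf 0}$ to $\gamma_i$ are geodesics in their own configurations, and both lie where the configurations agree. So they have equal times. The same is true of the two final pieces. Thus the middle piece of $\gamma'$ has time exactly $S_j-S_i+\Delta$.

By the steadiness of $l'$, this piece has at most $C(L_2+\ell')$ edges, as does the middle piece of $\gamma$. For large $H$ the cut is therefore local. In particular $X=\Delta$ and $|\Delta|\leq K$ on good cuts, so that always
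\begin{equation}\label{s3}
\Delta\,1\{|\Delta|\leq K\}\geq X-W1\{W>K\}-2K\,1\{\mbox{the cut is not good}\}.
\end{equation}

{\em Step 4: most cuts are good.} We bound the $\MM_I$-measure of each way of failing, up to terms $o(1)$.

By (\ref{dom}), the event $W>K$ has measure at most $CJG(K)\Xi$. If $W\leq K<W'$, then either $T'\in I+[0,K]$, or $T'\leq\inf I\leq T'+W'$. By the primed versions of (\ref{dom}) and (\ref{jump}), this has measure at most $(CJG(K)+\eps_K)\Xi$.

When (a) holds, $T'\in I+[-K,K]$. Both geodesics cross their slabs, and each vertex lies in a slab for a set of $\xi$ of length at most $2g$. By Lemma 12, applied to both geodesics, the failure of (b) has measure at most $CJL^{-\delta_0}\Xi$. For the same reason, the failure of (c) has measure at most $C\nu_I(l\mbox{ is $(2K,\ell')$-tied})$.

Now remove the negligible events from the bounded variable in (\ref{s1}), and use (\ref{s3}), (\ref{s2}) and (\ref{dom}). Since $KG(K)+\int_K^\infty G\leq C\eps_K$, the left side of (\ref{flux}) is at least
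$$\rho(w)U(I)-C\big(J\eps_K+K^2+KJL^{-\delta_0}\big)\Xi-CK\,\nu_I(l\mbox{ is $(2K,\ell')$-tied})-o(\Xi).$$
Take $K$ large, then $L$ large, and then $J$ large. Choose $\ell'$ by Lemma 11. This proves (\ref{flux}). $\Box$

\section{Proofs of Theorems 1 and 2.}

Both theorems follow from a uniform statement about lines that cross the interface.

\head{Lemma 14.} {\em Fix $\beta,h,C_0>0$. Suppose that every supporting functional $\rho'$ at every point of the real segment spanned by ${\cal X}$ satisfies $\rho'(w)\geq\beta$. If $|t-\mu(x_0)|\leq C_0$, then
$$U((t,t+h])-\frac h{\rho(w)}\to0\quad\mbox{as }R\to\infty,$$
uniformly in $x_0$, $\rho$ and $t$.}

\head{Proof.} The measure $U$ has no atoms, so endpoints of intervals are immaterial. The left side of (\ref{flux}) telescopes and is at most $J$. Hence
$$\beta U(I)\leq J+\eps J\,\Xi\quad\mbox{whenever }|I|=J.$$
Take $J=2n$, and apply Lemma 10 to a unit interval with $\delta=1/2$ and $\zeta=2,4,\dots,2n$. The $n$ intervals on the right side tile an interval of length $J$. Averaging gives
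$$U([s,s+1])\leq\frac2\beta+\Big(\frac2\beta+1\Big)\eps\,\Xi\quad\mbox{for all }s.$$
With $\eps$ small, this shows that $\Xi\leq2+4/\beta$ for large $R$.

Let $x_-$ and $x_+$ be the endpoints of ${\cal X}$. By hypothesis, $\pm(\mu(x_\pm)-\mu(x_0))\geq\beta\lfloor R^{49/50}\rfloor$. Suppose that $I$ is within a bounded distance of $\mu(x_0)$. By Lemma 1, the telescoped sum in (\ref{flux}) tends to $J$ for $w$, and to $-J$ for $-w$. Using Lemma 13 for both, we see that for each $\eps$ and each large $J$, for large $R$,
\begin{equation}\label{long}
\Big|U(I)-\frac J{\rho(w)}\Big|\leq\eps J.
\end{equation}

Fix $0<\delta<h/2$ and a large $n$. Apply Lemma 10 to $(t,t+h)$ with $\zeta=i(h+2\delta)$ for $1\leq i\leq n$. The intervals on the right side tile an interval of length $n(h+2\delta)$. By (\ref{long}),
$$U((t,t+h))\leq(h+2\delta)\big(1/\rho(w)+\eps\big)+o(1).$$
Next apply Lemma 10 to $(t+\zeta+\delta,\ t+\zeta+h-\delta)$ with $\zeta=i(h-2\delta)$ for $1\leq i\leq n$. These intervals tile an interval of length $n(h-2\delta)$, and each time the interval on the right side is $(t,t+h)$. By (\ref{long}),
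$$U((t,t+h))\geq(h-2\delta)\big(1/\rho(w)-\eps\big)-o(1).$$
Let $\eps$ and $\delta$ tend to zero. $\Box$

\medskip
Call $x$ {\em far} if $|\mu(x)-t|>t^{44/45}$. If $x$ is far and $\mu(x)\leq3t$, then Lemma 1 gives $\PP[t<T_x\leq t+h]\leq Ct^{-9/8}$. If $\mu(x)>3t$, this probability is at most $Ce^{-c|x|}$ by (\ref{dk1}) and (\ref{dk2}). Therefore
\begin{equation}\label{far}
\sum_{x\ \rm far}\PP[t<T_x\leq t+h]=o(t^{d-1}),
\end{equation}
and the same sum restricted to any one line is $o(1)$.

\head{Proof of Theorem 1.} Take $x_0=\lfloor t/\mu(w)\rfloor w$. Every supporting functional at a positive multiple of $w$ takes the value $\mu(w)$ at $w$. So Lemma 14 applies, with limit $h/\mu(w)$. The multiples of $w$ outside ${\cal X}$ are far, and they contribute $o(1)$. $\Box$

\head{Proof of Theorem 2.} For a primitive lattice vector $w$, let
$${\cal C}_w=\Big\{z\neq{\bf 0}:\ \mu\Big(\frac z{\mu(z)}-\frac w{\mu(w)}\Big)<\frac12\Big\}.$$
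Every supporting functional at a point of ${\cal C}_w$ is at least $\mu(w)/2$ at $w$. These open cones cover $\RR^d\setminus\{{\bf 0}\}$. By a partition of unity, we may assume that $f$ is supported in the interior of a closed subcone ${\cal C}'$ of one ${\cal C}_w$.

Consider the lattice lines parallel to $w$ that meet $\{\mu=t\}$ at a point $z\in{\cal C}'$. There are $O(t^{d-1})$ of them. On each one $z$ is unique, since $\mu$ is convex and is increasing along the line at $z$. Let $x_0$ be a vertex of the line nearest to $z$, and let $\rho_{x_0}$ be a supporting functional at $x_0$. For large $t$, Lemma 14 applies to all these lines, with $\beta=\mu(w)/2$.

Every $x$ with $f(x)\neq0$ that is not far lies in the set ${\cal X}$ of one of these lines. On each such set, $f$ varies by $o(1)$. By (\ref{far}) and Lemma 14,
\begin{equation}\label{riem}
\sum_xf(x)\PP[t<T_x\leq t+h]=h\sum_{\rm lines}\frac{f(z)}{\rho_{x_0}(w)}+o(t^{d-1}).
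\end{equation}

The lines project to a lattice of density $|w|_2$ in the hyperplane $w^\perp$. Let $z(y)$ be the point of $\partial{\bf B}\cap{\cal C}'$ whose projection is $y$, when there is one. Since $\mu$ is convex and homogeneous, it is differentiable at $z(y)$ for almost every such $y$. At a point of differentiability, the supporting functionals at nearby points converge to the gradient. By bounded convergence, the right side of (\ref{riem}) divided by $t^{d-1}$ tends to
$$h|w|_2\int\frac{f(z(y))}{\nabla\mu(z(y))\cdot w}\,dy=h\,\frac d{ds}\Big|_{s=1}\int_{\{\mu\leq s\}}f(z)\,dz=hd\int_{\bf B}f(z)\,dz.$$
The first equality follows by integrating along lines parallel to $w$, and the second by scaling. $\Box$

\section{Proof of Theorem 3.}

By Lemma 1, with probability at least $1/2$ we have $|B(t)|\geq ct^d$ for large $t$. The edge isoperimetric inequality on $\ZZ^d$ then gives the lower bound.

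For the upper bound, let $e$ join $x$ to $y$, and let $T^e$ denote passage times from ${\bf 0}$ with $e$ deleted. If $T_x\leq t<T_y$, then $T^e_x\leq t<T^e_y$ and $t(e)>t-T^e_x$. The event $\{T^e_x\leq t<T^e_y\}$ and the time $T_x^e$ are independent of $t(e)$, and on this event $T_x=T^e_x$. Hence
$$\PP[T_x\leq t<T_y]\leq\EE[1-F(t-T_x);\ T_x\leq t].$$
By Theorem 2 and (\ref{kes}), the expected number of vertices with $T_x$ in a given unit interval below $t$ is at most $Ct^{d-1}$. Summing over $x$ and $y$ gives
$$\EE|\partial B(t)|\leq Ct^{d-1}\sum_{i\geq0}(1-F(i))\leq Ct^{d-1}.$$

Now suppose that the times are exponential with mean one, and put $\phi(t)=\EE|\partial B(t)|$. By the lack of memory, $B(t)$ gains a vertex at rate $|\partial B(t)|$. Thus
$$\EE|B(t+h)\setminus B(t)|=\int_t^{t+h}\phi(s)\,ds.$$
An edge remains in the boundary until its outer endpoint is reached, which happens at rate at most $2d$. So $\phi(s')\geq e^{-2d(s'-s)}\phi(s)$ for $s'\geq s$. It follows that
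$$\frac{e^{-2dh}}h\int_{t-h}^t\phi(s)\,ds\ \leq\ \phi(t)\ \leq\ \frac{e^{2dh}}h\int_t^{t+h}\phi(s)\,ds.$$
Divide by $t^{d-1}$, apply Theorem 2, and let $h\to0$. $\Box$

\begin{center}
{\bf\large References}
\end{center}
{\parindent0pt\parskip3pt
Alexander, K. S. (1997). Approximation of subadditive functions and convergence rates in limiting-shape results. {\em Ann. Probab.} {\bf 25} 30--55.

Armstrong, S. and Bou-Rabee, A. (2026). Fluctuation bounds for rotationally invariant first-passage percolation. arXiv:2610.42124.

Basu, R., Sidoravicius, V. and Sly, A. (2026). Rotationally invariant first passage percolation: Breaking the $n/\log n$ variance barrier. arXiv:2604.01214.

Benjamini, I., Kalai, G. and Schramm, O. (2003). First passage percolation has sublinear distance variance. {\em Ann. Probab.} {\bf 31} 1970--1978.

van den Berg, J. and Kesten, H. (1993). Inequalities for the time constant in first-passage percolation. {\em Ann. Appl. Probab.} {\bf 3} 56--80.

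Blackwell, D. (1948). A renewal theorem. {\em Duke Math. J.} {\bf 15} 145--150.

Bouch, G. (2015). The expected perimeter in Eden and related growth processes. {\em J. Math. Phys.} {\bf 56} 123302.

Cox, J. T. and Durrett, R. (1981). Some limit theorems for percolation processes with necessary and sufficient conditions. {\em Ann. Probab.} {\bf 9} 583--603.

Cox, J. T., Gandolfi, A., Griffin, P. S. and Kesten, H. (1993). Greedy lattice animals I: Upper bounds. {\em Ann. Appl. Probab.} {\bf 3} 1151--1169.

Damron, M., Hanson, J. and Lam, W.-K. (2018). The size of the boundary in first-passage percolation. {\em Ann. Appl. Probab.} {\bf 28} 3184--3214.

Damron, M., Hanson, J. and Sosoe, P. (2015). Sublinear variance in first-passage percolation for general distributions. {\em Probab. Theory Related Fields} {\bf 163} 223--258.

Damron, M. and Kubota, N. (2016). Rate of convergence in first-passage percolation under low moments. {\em Stochastic Process. Appl.} {\bf 126} 3065--3076.

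Gou\'er\'e, J.-B. (2014). Monotonicity in first-passage percolation. {\em ALEA} {\bf 11} 565--569.

Hammersley, J. M. and Welsh, D. J. A. (1965). First-passage percolation, subadditive processes, stochastic networks, and generalized renewal theory. In {\em Bernoulli, Bayes, Laplace Anniversary Volume} 61--110. Springer, Berlin.

Janjigian, C., Rassoul-Agha, F. and Sepp\"al\"ainen, T. (2026). Differentiability of the shape function in the planar corner growth model. arXiv:2611.33433.

Junk, S. and Lacoin, H. (2024). Strong disorder and very strong disorder are equivalent for directed polymers. Preprint.

Kesten, H. (1986). Aspects of first passage percolation. {\em Lecture Notes in Math.} {\bf 1180} 125--264. Springer, Berlin.

Kesten, H. (1993). On the speed of convergence in first-passage percolation. {\em Ann. Appl. Probab.} {\bf 3} 296--338.

OpenAI (2026). Strict convexity and differentiability of the planar exponential first-passage limit shape. Preprint, github.com/openai/math.

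Ruzmaikina, A. and Aizenman, M. (2005). Characterization of invariant measures at the leading edge for competing particle systems. {\em Ann. Probab.} {\bf 33} 82--113.

Smythe, R. T. and Wierman, J. C. (1978). {\em First-Passage Percolation on the Square Lattice.} Lecture Notes in Math. {\bf 671}. Springer, Berlin.

Talagrand, M. (1995). Concentration of measure and isoperimetric inequalities in product spaces. {\em Publ. Math. Inst. Hautes \'Etudes Sci.} {\bf 81} 73--205.

Zhang, Y. (2010). On the concentration and the convergence rate with a moment condition in first passage percolation. {\em Stochastic Process. Appl.} {\bf 120} 1317--1341. arXiv:0808.3021.
\par}
\end{document}
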